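\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Theorem}[Definition]{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Hess}{{\rm Hess}\,}
\newcommand{\HH}{\mathcal H}
\newcommand{\Reg}{\mathcal R}
\newcommand{\e}{{\rm e}}
\newcommand{\ppi}{{\boldsymbol\pi}}

\title{Rectifiability of medial axes in $\RCD(K,N)$ spaces and applications to optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
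\noindent We describe the set where minimizing geodesics fail to be unique in an $\RCD(K,N)$ space of essential dimension $n$.
\begin{itemize}
\item[-] The points joined to a closed set by more than one shortest geodesic form an $(n-1)$-rectifiable set. At almost all of them, with respect to the Hausdorff measure of codimension one, there are exactly two shortest geodesics and these make a positive angle. The space may be collapsed.
\item[-] The regular points at which the Hopf--Lax formula, with an arbitrary datum, has more than one minimizing geodesic are covered by countably many bi-Lipschitz copies of subsets of $\R^{n-1}$ and by a set of codimension strictly larger than one.
\end{itemize}
\noindent It follows that on non-collapsed spaces the Brenier--McCann theorem holds for every initial measure which vanishes on $\HH^{N-1}$-rectifiable sets.
\end{abstract}

\tableofcontents

\section{Introduction}

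Let $E$ be a non-empty closed subset of a proper geodesic space. Its \emph{medial axis} is
\[
\Sigma(E):=\{x\ :\ \text{there are at least two shortest geodesics from $x$ to $E$}\}\,.
\]
On an $n$-dimensional Riemannian manifold this is the set of points outside $E$ where the distance $\sfd_E$ is not differentiable, and when $E$ is a point its closure is the cut locus. Its structure is classical. The function $\sfd_E$ is locally semiconcave outside $E$, so the theorems of Zaj\'i\v cek \cite{Zajicek} and Alberti--Ambrosio--Cannarsa \cite{AAC} show that $\Sigma(E)$ is $(n-1)$-rectifiable, and that three or more shortest geodesics occur only in codimension two. See \cite{ItohTanaka,MantegazzaMennucci} for finer results.

The same picture lies behind the sharp forms of Brenier's theorem. A Kantorovich potential for the quadratic cost is the value at time $1$ of the Hopf--Lax formula
\begin{equation}\label{eq:HL}
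Q_tg(x):=\inf_{y}\Big\{g(y)+\frac{\sfd^2(x,y)}{2t}\Big\}
\end{equation}
for some $g$ with values in $\R\cup\{+\infty\}$. We call a geodesic $\gamma$, parametrized on $[0,1]$, a \emph{$g$-geodesic} if $Q_1g(\gamma_0)$ is finite and the infimum defining it is attained at $\gamma_1$. We write $\Sigma(g)$ for the set of starting points of at least two $g$-geodesics, so that $\Sigma(E)$ corresponds to $g=0$ on $E$ and $g=+\infty$ elsewhere. Mass can split only on $\Sigma(g)$. On a manifold this set is rectifiable, and optimal maps therefore exist from any measure which does not charge $(n-1)$-rectifiable sets \cite{GangboMcCann,McCann,GigliInverse}.

\medskip

A lower bound on the sectional curvature preserves semiconcavity, and this existence theorem has been extended to Alexandrov spaces by Bertrand and by Rajala--Schultz (see \cite{RajalaSchultz} and the references therein). Much less is available under a lower bound on the Ricci curvature. Gigli--Rajala--Sturm \cite{GRS} proved that in an $\RCD(K,N)$ space $(\X,\sfd,\mm)$ the set $\Sigma(g)$ is $\mm$-negligible, and Cavalletti--Mondino \cite{CavallettiMondino} expressed the singular part of $\Delta\sfd_E$ in terms of endpoints of geodesics. Neither result describes the geometry of $\Sigma(E)$. Rajala and Schultz \cite{RajalaSchultz} ask whether absolute continuity of the initial measure can be relaxed in this setting, as it can in Alexandrov spaces.

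Two ingredients of the classical argument are missing. First, the angle between two geodesics need not exist, even at a regular point of a non-collapsed Ricci limit space \cite{ColdingNaber}. Second, without Toponogov's theorem there is no evident reason for two distinct geodesics to leave a point in different directions. If they are tangent, their presence puts no first order constraint on the shape of $\Sigma(g)$.

\medskip

\noindent\textbf{Main contributions}. We show that both difficulties are confined to sets too small to matter. Let $n$ be the essential dimension of $\X$ and $\Reg$ the set of points whose only tangent space is $\R^n$. We denote by $\HH^{(\alpha)}$ the Hausdorff measure of codimension $\alpha$, built from the gauge $\mm(B_r(x))/r^\alpha$. If $\X$ is non-collapsed, i.e.\ $\mm=\HH^N$, then $n=N$ and $\HH^{(\alpha)}$ is locally comparable to $\HH^{N-\alpha}$. A \emph{$k$-piece} is a subset of $\X$ which is bi-Lipschitz equivalent to a subset of $\R^k$.

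\begin{Theorem}[Medial axes]\label{thm:1}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,N)$ space with $K\in\R$, $N\in(1,\infty)$, and let $E\subset\X$ be closed and non-empty. Then, after removing an $\HH^{(1)}$-negligible set from $\Sigma(E)$:
\begin{itemize}
\item[(i)] $\Sigma(E)$ is contained in $\Reg$ and is a countable union of $(n-1)$-pieces of finite $\HH^{(1)}$-measure;
\item[(ii)] from each point of $\Sigma(E)$ there are exactly two shortest geodesics $\gamma,\gamma'$ to $E$, and the limit $\lim_{t\downarrow0}\sfd(\gamma_t,\gamma'_t)/t$ exists and is positive.
\end{itemize}
\end{Theorem}

Inside $\Reg$ the datum can be arbitrary, and the exceptional set is smaller by a power.

\begin{Theorem}[Hopf--Lax formula]\label{thm:2}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,N)$ space with $K\in\R$, $N\in(1,\infty)$, and put $\sigma:=\frac1{8N+10}$. For every $g:\X\to\R\cup\{+\infty\}$ there is a set $\mathcal N$ with $\HH^{(1+\sigma)}(\mathcal N)=0$ such that:
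\begin{itemize}
\item[(i)] if $\gamma\neq\gamma'$ are $g$-geodesics starting from the same point of $\Reg\setminus\mathcal N$, then $\lim_{t\downarrow0}\sfd(\gamma_t,\gamma'_t)/t$ exists and is positive;
\item[(ii)] $(\Sigma(g)\cap\Reg)\setminus\mathcal N$ is a countable union of $(n-1)$-pieces.
\end{itemize}
\end{Theorem}

In a non-collapsed space the complement of $\Reg$ is itself rectifiable \cite{DePhilippisGigli,BNS}, so Theorem \ref{thm:2} controls the whole of $\Sigma(g)$. Recall that a set is $\HH^{N-1}$-rectifiable if it is covered, up to an $\HH^{N-1}$-negligible set, by countably many Lipschitz images of subsets of $\R^{N-1}$.

\begin{Theorem}[Optimal maps]\label{thm:3}
Let $(\X,\sfd,\HH^N)$ be a non-collapsed $\RCD(K,N)$ space with $N\geq2$, and let $\mu,\nu\in\mathscr P_2(\X)$. If $\mu$ vanishes on $\HH^{N-1}$-rectifiable Borel sets, then there is a unique optimal geodesic plan from $\mu$ to $\nu$, and it is induced by a map.
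\end{Theorem}

In particular $\mu$ may be concentrated on a set of finite $\HH^{N-1}$-measure: the normalized restriction of $\HH^{N-1}$ to a purely unrectifiable set is admissible. Variants for spaces without boundary and for collapsed spaces are given in Section \ref{sec:ot}, where we also indicate what our method leaves open.

\bigskip

Let us describe the proofs. If $u_t,v_t$ solve the Hamilton--Jacobi equation $\partial_tu+\frac12|\nabla u|^2=0$, then
\begin{equation}\label{eq:transport}
\partial_t(u_t-v_t)+\Big\langle\frac{\nabla u_t+\nabla v_t}{2},\nabla(u_t-v_t)\Big\rangle=0\,.
\end{equation}
Upper bounds on $\Delta u_t$ and $\Delta v_t$ give an upper bound on the divergence of the drift. This is the classical route to uniqueness and $L^1$-stability for such equations \cite{Douglis,Lions,LinTadmor}. In Section \ref{sec:volume} we apply it to a bump function of $u_t-v_t$. When the two data are finite on sets at positive distance, we find that $\{|u_t-v_t|<\eps\}$ locally has measure $O(\eps)$.

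This bound is about size, and rectifiability requires three more steps. In Section \ref{sec:velocity} we prove that, outside a set of codimension $\frac32$, the space is Euclidean at a polynomial rate around regular points. At such points \emph{every} geodesic has an initial velocity. Next, if two $g$-geodesics have the same velocity, then a short way along them $u_t-v_t$ is polynomially smaller than its Lipschitz bound would suggest. The volume estimate then confines tangencies to codimension larger than one (Proposition \ref{pro:tangent}), and where velocities differ the cone argument of \cite{Zajicek,AAC} applies. Finally, for distance functions we show that almost every point of a bisector lies on the essential boundary of a Voronoi cell (Proposition \ref{pro:bisector}). By a theorem of Bru\`e--Pasqualetto--Semola \cite{BPS2}, almost all such points are regular.

\section{Preliminaries}

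\subsection{Calculus on \texorpdfstring{$\RCD$}{RCD} spaces}

From now on $(\X,\sfd,\mm)$ is an $\RCD(K,N)$ space with $N\in(1,\infty)$, with full support and not reduced to a point. It is proper and geodesic. Geodesics are minimizing, have constant speed and are parametrized on $[0,1]$, and $\e_t(\gamma):=\gamma_t$. For $S\subset\X$ we put $B_r(S):=\{\sfd_S<r\}$. We use the calculus of \cite{Gigli15,Gigli18}. The letters $C,c$ denote positive constants which may change from line to line.

On sets of bounded diameter the following hold, with constants depending only on $K$, $N$ and the bound on the diameter \cite{Sturm,RajalaPoincare}: the {\bf doubling} inequality $\mm(B_R(x))\leq C(R/r)^N\mm(B_r(x))$ for $r\leq R$; the {\bf Poincar\'e inequality}
\begin{equation}\label{eq:poincare}
\fint_{B_r(x)}\Big|f-\fint_{B_r(x)}f\,\d\mm\Big|\,\d\mm\leq Cr\fint_{B_{2r}(x)}|\nabla f|\,\d\mm\,;
\end{equation}
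and, for $F$ compact and $z\in\X$, the {\bf measure contraction} estimate
\begin{equation}\label{eq:mcp}
\mm(\{y:\ y\text{ is a midpoint of $z$ and a point of $F$}\})\geq c\,\mm(F)\,.
\end{equation}
For locally Lipschitz $f$, the function $|\nabla f|$ agrees $\mm$-a.e.\ with the slope of $f$ \cite{Cheeger}. In particular $|\nabla\sfd_A^2/2|=\sfd_A$ $\mm$-a.e.\ for any non-empty closed set $A$.

Given a locally Lipschitz function $u$ and an open set $O$, we write $\Delta u\leq\Lambda$ in $O$ if
\begin{equation}\label{eq:weaklap}
-\int\langle\nabla u,\nabla\eta\rangle\,\d\mm\leq\Lambda\int\eta\,\d\mm
\end{equation}
for every Lipschitz $\eta\geq0$ with compact support in $O$. The {\bf Laplacian comparison} theorem \cite{Gigli15} implies
\begin{equation}\label{eq:lapcomp}
\Delta\tfrac12\sfd^2(\cdot,y)\leq C(K,N,R)\qquad\text{in }B_R(y)\,.
\end{equation}

There is an integer $n\in[1,N]$, the {\bf essential dimension}, such that $\mm$ is concentrated on the set $\Reg$ of points whose only pointed measured tangent is $\R^n$ with the normalized Lebesgue measure \cite{MondinoNaber,BrueSemola}. The tangent module has dimension $n$ \cite{GigliPasqualetto}.

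For a map $U=(U_1,\ldots,U_n)$ let $G_U:=(\langle\nabla U_i,\nabla U_j\rangle)_{ij}$ be its Gram matrix. A harmonic map $U:B_R(x)\to\R^n$ is {\bf $\delta$-splitting} if it is $C_N$-Lipschitz and
\[
R^2\fint_{B_R(x)}|\Hess U|^2\,\d\mm\leq\delta\,,\qquad\fint_{B_R(x)}|G_U-{\rm Id}|\,\d\mm\leq\delta\,.
\]
For a suitable $C_N$, if $x\in\Reg$ and $\delta>0$, such a map exists on $B_R(x)$ for every sufficiently small $R$ \cite[Section 3]{BPS1}. The Leibniz rule gives $|\nabla G_U|\leq C|\Hess U|$. Multiplying by the cut-off functions of \cite{MondinoNaber}, we see that on smaller balls the $U_i$'s agree with functions in the domain $D(\Delta)$ of the Laplacian.

We shall also differentiate functions twice along geodesics. The formula below is due to Gigli--Tamanini \cite{GigliTamanini}. For uniqueness, the density bound and the identity for $|\nabla\phi_t|$ see \cite{GRS}, \cite{RajalaDensity} and \cite{AGS} respectively.

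\begin{Theorem}\label{thm:second}
Let $\mu_0,\mu_1\leq D\mm$ be probability measures concentrated on a ball of radius $1$, and let $\ppi$ be the unique optimal geodesic plan between them. Then $(\e_t)_*\ppi\leq C(K,N)D\mm$ for every $t$. Moreover, there are locally Lipschitz functions $\phi_t$, $t\in(0,1)$, with $|\nabla\phi_t|(\gamma_t)=\sfd(\gamma_0,\gamma_1)$ for $\ppi$-a.e.\ $\gamma$, such that for every $h\in D(\Delta)$ the map $[0,1]\ni t\mapsto h\circ\e_t\in L^2(\ppi)$ is of class $C^2$ and
\[
\frac{\d}{\d t}h\circ\e_t=\langle\nabla h,\nabla\phi_t\rangle\circ\e_t\,,\qquad\frac{\d^2}{\d t^2}h\circ\e_t=\Hess h(\nabla\phi_t,\nabla\phi_t)\circ\e_t\,.
\]
\end{Theorem}

\subsection{Codimension and sets of finite perimeter}

For $\alpha>0$ put $h_\alpha(B_r(x)):=\mm(B_r(x))/r^\alpha$. Let $\HH^{(\alpha)}_\rho(S)$ be the infimum of $\sum_ih_\alpha(B_i)$ over countable coverings of $S$ by balls of radius at most $\rho$, and let $\HH^{(\alpha)}:=\lim_{\rho\downarrow0}\HH_\rho^{(\alpha)}$. This is a Borel regular outer measure, and $\HH^{(\alpha)}\leq\HH^{(\alpha')}$ for $\alpha\leq\alpha'$. Covering a bounded set $S$ by balls centered on a maximal $r$-separated subset, we get
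\begin{equation}\label{eq:minkowski}
\HH^{(\alpha)}(S)\leq C\liminf_{r\downarrow0}r^{-\alpha}\mm(B_r(S))\,.
\end{equation}
We need the following form of the usual density theorem.

\begin{Lemma}\label{le:density}
There is $\eta_0=\eta_0(K,N)>0$ with the following property. Assume that for every $x\in S$ and every sufficiently small $r$, depending on $x$, the set $S\cap B_r(x)$ is covered by balls $B_i$ of radius at most $r/2$ with $\sum_ih_\alpha(B_i)\leq\eta_0h_\alpha(B_r(x))$. Then $\HH^{(\alpha)}(S)=0$.
\end{Lemma}

\begin{proof}
Splitting $S$ into countably many parts, we may suppose that it is bounded and that the assumption holds for all $r\leq r_0$, with $r_0\leq1$ independent of $x$. Let $\rho\leq r_0/2$. A ball $B$ of radius $r\leq\rho$ which contains a point $x\in S$ lies in $B_{2r}(x)$, and $h_\alpha(B_{2r}(x))\leq C(K,N)h_\alpha(B)$. Applying the assumption to each ball of a covering we obtain $\HH^{(\alpha)}_\rho(S)\leq C\eta_0\HH^{(\alpha)}_\rho(S)$. Since $\HH^{(\alpha)}_\rho(S)$ is finite, it vanishes if $C\eta_0<1$.
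\end{proof}

A Borel set $F$ has {\bf locally finite perimeter} if its characteristic function is the $L^1_{\rm loc}$-limit of locally Lipschitz functions whose gradients are bounded in $L^1_{\rm loc}$. Its {\bf essential boundary} $\partial^eF$ consists of the points where both $F$ and $\X\setminus F$ have positive upper density. By Ambrosio's theorem \cite{Ambrosio} the perimeter measure and the restriction of $\HH^{(1)}$ to $\partial^eF$ have the same negligible sets, and by \cite{BPS2} the perimeter measure is concentrated on $\Reg$. Thus
\begin{equation}\label{eq:perreg}
F\text{ has locally finite perimeter}\qquad\Rightarrow\qquad\HH^{(1)}(\partial^eF\setminus\Reg)=0\,.
\end{equation}

\subsection{The Hopf--Lax semigroup}

The triangle inequality and \eqref{eq:HL} give
\begin{equation}\label{eq:semigroup}
Q_{s+t}g(x)\leq Q_tg(y)+\frac{\sfd^2(x,y)}{2s}\qquad\forall x,y\in\X,\ s,t>0\,.
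\end{equation}
If $\gamma$ is a $g$-geodesic, we can use $\gamma_1$ as a competitor for $Q_{1-s}g(\gamma_s)$ and obtain
\begin{equation}\label{eq:along}
Q_1g(\gamma_0)=Q_{1-s}g(\gamma_s)+\frac{\sfd^2(\gamma_0,\gamma_s)}{2s}\qquad\forall s\in(0,1)\,.
\end{equation}
If a $g$-geodesic exists, then $g$ and $Q_{1-s}g$ are bounded below on bounded sets. Moreover, \eqref{eq:semigroup} and \eqref{eq:along} show that
\begin{equation}\label{eq:restrict}
\gamma\text{ is a $g$-geodesic}\qquad\Rightarrow\qquad t\mapsto\gamma_{st}\text{ is an $(sQ_{1-s}g)$-geodesic.}
\end{equation}

By a \emph{datum on $A$} we mean a function $a:\X\to\R\cup\{+\infty\}$ which is bounded below, equals $+\infty$ outside $A$ and is finite somewhere. If $A$ is bounded, then $Q_ta$ is a locally uniform limit of functions $Q_ta_j$, where $a_j$ is a datum on a finite subset of $A$. To see this, split $A$ into finitely many sets of diameter at most $1/j$ and keep in each of them a point where $a$ is within $1/j$ of its infimum.

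\begin{Lemma}\label{le:laplacian}
Let $a$ be a datum on $B_R(o)$ and $t>0$. Then, for some $\Lambda=\Lambda(K,N,R)$, we have $|\nabla Q_ta|\leq\Lambda/t$ and $\Delta Q_ta\leq\Lambda/t$ in $B_{8R}(o)$.
\end{Lemma}

\begin{proof}
The gradient bound is clear. Inequality \eqref{eq:weaklap} passes to uniform limits of equi-Lipschitz functions. In view of \eqref{eq:lapcomp} it therefore suffices to show that if \eqref{eq:weaklap} holds for $u$ and $v$, then it holds for $\min\{u,v\}$. Put $\theta:=\min\{1,(u-v)^+/\eps\}$, test the inequality for $u$ with $\eta(1-\theta)$ and that for $v$ with $\eta\theta$, and add. After dropping the non-negative term $\int\eta\langle\nabla(u-v),\nabla\theta\rangle\,\d\mm$ from the left-hand side, we let $\eps\downarrow0$.
\end{proof}

\section{Volume estimates for the difference of two solutions}\label{sec:volume}

We first record an elementary consequence of an upper bound on the Laplacian.

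\begin{Lemma}\label{le:energy}
Assume that $|\nabla u|,|\nabla v|\leq\Lambda$ and $\Delta u,\Delta v\leq\Lambda$ in $B_{8R}(o)$. Let $k\in\R$ and $f:=u-v-k$. Then
\[
\int_{B_{5R}(o)\cap\{|f|<\eps\}}|\nabla f|^2\,\d\mm\leq4\eps\Lambda(1+R^{-1})\,\mm(B_{7R}(o))\qquad\forall\eps>0\,.
\]
\end{Lemma}

\begin{proof}
Let $\eta:=(1-\sfd_{B_{5R}(o)}/R)^+$ and $T:=\max\{-\eps,\min\{f,\eps\}\}$. Test \eqref{eq:weaklap} for $u$ with $\eta(\eps-T)$ and for $v$ with $\eta(\eps+T)$. Adding the two inequalities we get
\[
\int\eta\langle\nabla f,\nabla T\rangle\,\d\mm\leq4\eps\Lambda\int(\eta+|\nabla\eta|)\,\d\mm\,.\qedhere
\]
\end{proof}

The next result removes the weight $|\nabla f|^2$, which may be small precisely where two geodesics are almost tangent.

\begin{Proposition}\label{pro:volume}
Let $A,B\subset B_R(o)$ be at distance at least $\delta>0$, and let $a,b$ be data on $A,B$ respectively. Then for every $t\in(0,1]$ and $\eps>0$
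\begin{equation}\label{eq:volume}
\mm\big(B_R(o)\cap\{|Q_ta-Q_tb|<\eps\}\big)\leq C(K,N,R,\delta)\,\mm(B_R(o))\,\eps\,.
\end{equation}
\end{Proposition}

\begin{proof}
The constant is claimed to be independent of $a,b$. Since $tQ_ta=Q_1(ta)$, it suffices to prove \eqref{eq:volume} at time $1$. By approximation and Fatou's lemma we may also suppose that $A,B$ are finite. Put
\[
u_t:=Q_ta-\min a\,,\qquad v_t:=Q_tb-\min b\,,\qquad f_t:=Q_ta-Q_tb\,,\qquad w_t:=u_t+v_t\,.
\]
Each of $u_t,v_t$ is a minimum of finitely many functions of the form $\sfd^2(\cdot,y)/2t+{\rm const}$. By locality of the gradient they solve $\partial_tu+\frac12|\nabla u|^2=0$ a.e.\ in $(0,1]\times\X$. Hence, with $V_t:=\frac12\nabla w_t$, we have \eqref{eq:transport} and a companion inequality:
\begin{equation}\label{eq:pair}
\begin{split}
\partial_tf_t+\langle V_t,\nabla f_t\rangle&=0\,,\\
\partial_tw_t+\langle V_t,\nabla w_t\rangle&=\langle\nabla u_t,\nabla v_t\rangle\geq-\tfrac14|\nabla f_t|^2\,.
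\end{split}
\end{equation}
Choose $C^1$ functions $\Phi,\chi:\R\to[0,1]$ as follows. The function $\Phi$ equals $1$ on $[-\eps,\eps]$ and vanishes outside $(-2\eps,2\eps)$. The function $\chi$ equals $1$ on $(-\infty,4R^2]$, vanishes on $[8R^2,\infty)$ and satisfies $-R^{-2}\leq\chi'\leq0$. Define
\[
\zeta_t:=\Phi(f_t)\chi(w_t)\,,\qquad I(t):=\int\zeta_t\,\d\mm\,.
\]
From $w_t\geq(\sfd_A^2+\sfd_B^2)/2t\geq\delta^2/4t$ we see that $\zeta_t$ vanishes outside $B_{5R}(o)$ for $t\leq1$, and that $I(t_0)=0$ for $t_0:=\delta^2/(32R^2)<1$. Also, $w_1\leq4R^2$ on $B_R(o)$, so $I(1)$ bounds the left-hand side of \eqref{eq:volume}.

The function $\zeta$ is Lipschitz on $[t_0,1]\times\X$, and \eqref{eq:pair} gives
\[
\partial_t\zeta_t\leq-\langle V_t,\nabla\zeta_t\rangle+\frac{1}{4R^2}\Phi(f_t)|\nabla f_t|^2\,.
\]
We integrate over $B_{5R}(o)$, estimating the first term by Lemma \ref{le:laplacian} and the second by Lemma \ref{le:energy}. By doubling, the result is
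\[
I'(t)\leq\frac{\Lambda}{t_0}I(t)+C\eps\,\mm(B_R(o))\qquad\text{a.e. }t\in[t_0,1]\,.
\]
Gr\"onwall's lemma concludes the proof.
\end{proof}

\section{Initial velocity of geodesics}\label{sec:velocity}

Qualitative closeness to $\R^n$ at small scales does not prevent a geodesic from turning infinitely often near its initial point. A polynomial rate does. We fix
\[
\beta:=\frac1{4N+4}\,.
\]

\begin{Definition}[Flat chart]
A flat chart consists of a bounded set $\Omega\subset\X$, constants $C,r_0>0$, a Lipschitz map $U:B_{r_0}(\Omega)\to\R^n$ and scalar products $\langle\cdot,\cdot\rangle_x$ on $\R^n$, $x\in\Omega$, such that $\frac12|w|\leq|w|_x\leq2|w|$ for all $w\in\R^n$ and
\begin{equation}\label{eq:flat}
\big||U(y)-U(z)|_x-\sfd(y,z)\big|\leq Cr^{1+\beta}\qquad\forall x\in\Omega,\ r\leq r_0,\ y,z\in B_r(x)\,.
\end{equation}
\end{Definition}

For the same points we then have
\begin{equation}\label{eq:flat2}
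\big||U(y)-U(z)|^2_x-\sfd^2(y,z)\big|\leq Cr^{2+\beta}\,,
\end{equation}
and $U$ is bi-Lipschitz on every subset of $\Omega$ of sufficiently small diameter.

The proof of the next result combines the weighted maximal function argument of \cite{BPS1} with a quantitative version of Cheeger--Colding's passage from Hessian estimates to distance estimates \cite{CheegerColding}.

\begin{Proposition}\label{pro:charts}
There are countably many flat charts whose domains $\Omega$ cover $\Reg$ up to an $\HH^{(3/2)}$-negligible set.
\end{Proposition}

\begin{proof}
Let $\delta=\delta(K,N)\in(0,1)$ be small. Consider the balls $B_R(x_0)$ with $R\leq1$ rational and $x_0$ in a fixed countable dense set. On each of them which carries a $\delta$-splitting map we choose one, say $U$. We let $\Omega$ be the set of $x\in B_{R/2}(x_0)$ such that
\begin{equation}\label{eq:good}
s^2\fint_{B_s(x)}|\Hess U|^2\,\d\mm\leq\sqrt\delta\,\Big(\frac sR\Big)^{1/2}\qquad\forall s\leq R/50\,.
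\end{equation}

\noindent{\bf The sets $\Omega$ almost cover $\Reg$}. Each $x\in B_{R/2}(x_0)\setminus\Omega$ is the center of a ball $B_s(x)$, $s\leq R/50$, with
\[
h_{3/2}(B_s(x))\leq\delta^{-1/2}R^{1/2}\int_{B_s(x)}|\Hess U|^2\,\d\mm\,.
\]
By Vitali's lemma, $B_{R/2}(x_0)\setminus\Omega$ is thus covered by balls $B_i$ of radius at most $R/10$ with
\begin{equation}\label{eq:bad}
\sum_ih_{3/2}(B_i)\leq C(K,N)\sqrt\delta\,h_{3/2}(B_R(x_0))\,.
\end{equation}
Now let $x\in\Reg$ and let $r$ be small. Pick $x_0$ in the dense set with $\sfd(x,x_0)<r$, and a rational $R\in[4r,5r]$. A $\delta'$-splitting map on $B_{6r}(x)$, with $\delta'$ much smaller than $\delta$, restricts to a $\delta$-splitting map on $B_R(x_0)$. So this ball belongs to our family, and $B_r(x)\subset B_{R/2}(x_0)$. By \eqref{eq:bad}, if $\delta$ is small enough, Lemma \ref{le:density} applies to the set of points of $\Reg$ which lie in none of the sets $\Omega$.

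\noindent{\bf The scalar products}. Let $x\in\Omega$. By \eqref{eq:poincare} and \eqref{eq:good}, the mean oscillation of $G_U$ on $B_s(x)$ is at most $C\delta^{1/4}(s/R)^{1/4}$ for $s\leq R/100$. Summing over dyadic scales, the averages of $G_U$ converge to a symmetric matrix $G_x$ with
\[
\fint_{B_s(x)}|G_U-G_x|\,\d\mm\leq C\delta^{1/4}\Big(\frac sR\Big)^{1/4}\,,\qquad|G_x-{\rm Id}|\leq C\delta^{1/4}\,,
\]
where $C=C(K,N)$. For small $\delta$ the norm $|w|_x:=|G_x^{-1/2}w|$ therefore satisfies the required bounds. From now on constants may depend on $R$, but not on $x$. The map $\tilde U:=G_x^{-1/2}U$ satisfies, for small $r$,
\begin{equation}\label{eq:decay}
\fint_{B_{4r}(x)}\big(|G_{\tilde U}-{\rm Id}|+r|\Hess\tilde U|\big)\,\d\mm\leq Cr^{1/4}\,.
\end{equation}

\noindent{\bf Proof of \eqref{eq:flat}}. Let $y,z\in B_r(x)$ and $\kappa\in(0,1)$. Apply Theorem \ref{thm:second} to the normalized restrictions of $\mm$ to $B_{\kappa r}(y)$ and $B_{\kappa r}(z)$. Then $\ppi$-a.e.\ geodesic has length $\ell\leq4r$ and stays in $B_{4r}(x)$, and
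\[
(\e_t)_*\ppi\leq\frac{C\kappa^{-N}}{\mm(B_{4r}(x))}\,\mm\,.
\]
Put $W_t:=\frac{\d}{\d t}\tilde U\circ\e_t$. For every $t\in(0,1)$ and $\ppi$-a.e.\ $\gamma$ the formula for the second derivative gives
\[
|\tilde U(\gamma_1)-\tilde U(\gamma_0)-W_t(\gamma)|\leq\ell^2\int_0^1|\Hess\tilde U|(\gamma_s)\,\d s\,.
\]
Since the tangent module has dimension $n$, in an orthonormal frame $\d\tilde U$ is a square matrix, and its squared singular values are the eigenvalues of $G_{\tilde U}$. The formula for the first derivative then yields
\[
\big||W_t(\gamma)|-\ell\big|\leq\ell\,|G_{\tilde U}-{\rm Id}|(\gamma_t)\,.
\]
Integrating these two bounds in $t$ and $\gamma$ and using \eqref{eq:decay} we obtain
\[
\int\big||\tilde U(\gamma_1)-\tilde U(\gamma_0)|-\sfd(\gamma_0,\gamma_1)\big|\,\d\ppi(\gamma)\leq C\kappa^{-N}r^{5/4}\,.
\]
As $\tilde U$ is Lipschitz, the left-hand side of \eqref{eq:flat} is at most $Cr(\kappa+\kappa^{-N}r^{1/4})$. It remains to choose $\kappa:=r^\beta$.
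\end{proof}

\begin{Lemma}\label{le:velocity}
Let $(\Omega,U)$ be a flat chart and $L>0$. For every geodesic $\gamma$ of length at most $L$ starting from $x\in\Omega$ there is $\xi(\gamma)\in\R^n$ such that
\begin{equation}\label{eq:velocity}
|U(\gamma_t)-U(x)-t\xi(\gamma)|\leq Ct^{1+\beta/2}\qquad\forall t\leq t_0\,,
\end{equation}
where $C,t_0>0$ depend only on the chart and on $L$. Moreover $|\xi(\gamma)|_x$ is the length of $\gamma$, and for two geodesics starting from $x$ we have
\begin{equation}\label{eq:angle}
\lim_{t\downarrow0}\frac{\sfd(\gamma_t,\gamma'_t)}{t}=|\xi(\gamma)-\xi(\gamma')|_x\,.
\end{equation}
\end{Lemma}

\begin{proof}
Put $P_t:=U(\gamma_t)-U(x)$ and let $\lambda\in[\frac12,1]$. We have the Euclidean identity
\[
|P_{\lambda t}-\lambda P_t|_x^2=(1-\lambda)|P_{\lambda t}|_x^2+\lambda|P_{\lambda t}-P_t|_x^2-\lambda(1-\lambda)|P_t|_x^2\,.
\]
Its right-hand side vanishes if each norm is replaced by the corresponding distance in $\X$. By \eqref{eq:flat2} it is thus at most $Ct^{2+\beta}$, that is, $|P_{\lambda t}/(\lambda t)-P_t/t|\leq Ct^{\beta/2}$. Summing over dyadic scales we find that $P_t/t$ has a limit $\xi(\gamma)$ and that \eqref{eq:velocity} holds. The other claims follow from \eqref{eq:flat}.
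\end{proof}

\section{Rectifiability}

\subsection{Hopf--Lax formula}

In this subsection we fix $g:\X\to\R\cup\{+\infty\}$ and a flat chart $(\Omega,U)$. We begin with geodesics which cannot be told apart at first order.

\begin{Proposition}[Tangent geodesics]\label{pro:tangent}
Let $\mathcal T$ be the set of points of $\Omega$ from which there are $g$-geodesics $\gamma\neq\gamma'$ with $\xi(\gamma)=\xi(\gamma')$. Then $\HH^{(1+\sigma)}(\mathcal T)=0$.
\end{Proposition}

\begin{proof}
\noindent{\bf Reduction}. Two distinct geodesics differ at some rational time $s\in(0,1)$. By \eqref{eq:restrict}, after replacing $g$ with the countably many functions $sQ_{1-s}g$, we need only consider pairs with $\gamma_1\neq\gamma_1'$. By separability we can then fix bounded sets $A,B$ at positive distance, and suppose that each $x\in\mathcal T$ comes with $g$-geodesics $\gamma^x,\gamma'^x$ having the same velocity and ending in $A$ and $B$ respectively.

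Let $a,b$ be the data on $A,B$ obtained by restricting $g$, and put $u_t:=Q_ta$, $v_t:=Q_tb$. Then $\gamma^x$ is an $a$-geodesic, $\gamma'^x$ is a $b$-geodesic, their lengths are uniformly bounded, and
\begin{equation}\label{eq:equal}
u_1=v_1\qquad\text{on }\mathcal T\,.
\end{equation}
Fix a small $\tau>0$. In what follows constants do not depend on $\tau$ or on $x\in\mathcal T$. We put
\[
\rho:=\tau^{1+\beta/2}\,,\qquad z_x:=\gamma^x_{2\tau}\,,\qquad z_x':=\gamma'^x_{2\tau}\,,
\]
and write $\hat y$ for $U(y)$. All the points considered below lie within $C\tau$ of $x$, so the error in \eqref{eq:flat2} is at most $C\rho^2$. By \eqref{eq:velocity} we have $|\hat z_x-\hat z'_x|\leq C\rho$.

Let $M_x$ be the compact set of midpoints of $z_x$ and points of $\overline B_\rho(x)$. From \eqref{eq:mcp} we get
\begin{equation}\label{eq:bigM}
\mm(M_x)\geq c\,\mm(B_\rho(x))\,,
\end{equation}
while the parallelogram identity and \eqref{eq:flat2} give
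\begin{equation}\label{eq:mid}
\Big|\hat y-\frac{\hat x+\hat z_x}2\Big|+\Big|\hat y-\frac{\hat x+\hat z'_x}2\Big|\leq C\rho\qquad\forall y\in M_x\,.
\end{equation}

\noindent{\bf The two solutions are close on $M_x$}. Let $y\in M_x$. Using \eqref{eq:semigroup} twice and \eqref{eq:along} with $s=2\tau$ we obtain
\[
0\leq u_{1-\tau}(y)-u_1(x)+\frac{\sfd^2(x,y)}{2\tau}\leq\frac{\sfd^2(x,y)+\sfd^2(y,z_x)-\frac12\sfd^2(x,z_x)}{2\tau}\,.
\]
The last numerator differs from $2|\hat y-\frac12(\hat x+\hat z_x)|_x^2$ by at most $C\rho^2$, so by \eqref{eq:mid} it is at most $C\rho^2$. The same bounds hold with $v,z_x'$ in place of $u,z_x$. Subtracting and recalling \eqref{eq:equal} we conclude that
\begin{equation}\label{eq:close}
|u_{1-\tau}-v_{1-\tau}|\leq C\rho^2/\tau\qquad\text{on }M_x\,.
\end{equation}

\noindent{\bf The sets $M_x$ have little overlap}. Suppose that $x,x'\in\mathcal T$ and $M_x\cap M_{x'}\neq\emptyset$, so that $\sfd(x,x')\leq C\tau$. By \eqref{eq:semigroup} and \eqref{eq:along}, the point $z_x$ minimizes $u_{1-2\tau}+\sfd^2(x,\cdot)/4\tau$, and similarly for $x'$. Hence
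\[
\sfd^2(x,z_x)+\sfd^2(x',z_{x'})\leq\sfd^2(x,z_{x'})+\sfd^2(x',z_x)\,.
\]
Put $p:=U(x)-U(x')$ and $q:=U(z_x)-U(z_{x'})$. By \eqref{eq:flat2} this inequality gives $\langle p,q\rangle_x\geq-C\rho^2$. On the other hand, \eqref{eq:mid} at a common point of $M_x$ and $M_{x'}$ gives $|p+q|\leq C\rho$. Therefore
\[
|p|_x^2\leq|p+q|_x^2-2\langle p,q\rangle_x\leq C\rho^2\,,
\]
and $\sfd(x,x')\leq C\rho$ by \eqref{eq:flat2}.

\noindent{\bf Conclusion}. Let $(x_i)$ be a maximal $\rho$-separated subset of $\mathcal T$. By the previous step and doubling, each point of $\X$ belongs to at most $C$ of the sets $M_{x_i}$. These sets lie in a fixed ball containing $A$ and $B$. Thus \eqref{eq:bigM}, \eqref{eq:close} and Proposition \ref{pro:volume} yield
\[
\sum_i\mm(B_\rho(x_i))\leq C\,\mm\Big(\bigcup_iM_{x_i}\Big)\leq C\frac{\rho^2}{\tau}=C\rho^{1+\frac{\beta}{2+\beta}}\,.
\]
The balls $B_\rho(x_i)$ cover $\mathcal T$ and $\frac\beta{2+\beta}=\frac1{8N+9}>\sigma$. We conclude by letting $\tau\downarrow0$.
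\end{proof}

Distinct velocities are handled by the cone argument of \cite{Zajicek,AAC}. A related argument in bi-Lipschitz charts of Alexandrov spaces appears in \cite{RajalaSchultz}.

\begin{Proposition}[Transversal geodesics]\label{pro:strata}
For $1\leq k\leq n$, let $\Sigma_k$ be the set of points of $\Omega$ from which there are $k+1$ $g$-geodesics with affinely independent velocities. Then $\Sigma_k$ is a countable union of $(n-k)$-pieces.
\end{Proposition}

\begin{proof}
We may restrict to geodesics of length at most some $L$. Put $\varphi:=Q_1g$. Let $\gamma$ be a $g$-geodesic from $x\in\Omega$, and let $p(\gamma)$ be the linear form $\langle\xi(\gamma),\cdot\rangle_x$. Given $x'\neq x$ close to $x$, put $r:=\sfd(x,x')$ and $w:=U(x')-U(x)$, and define $t$ by $t^{1+\beta/2}=r$. By \eqref{eq:semigroup} and \eqref{eq:along}, followed by \eqref{eq:flat2} and \eqref{eq:velocity}, we have
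\begin{equation}\label{eq:superdiff}
\varphi(x')-\varphi(x)\leq\frac{\sfd^2(x',\gamma_t)-\sfd^2(x,\gamma_t)}{2t}\leq-p(\gamma)(w)+Cr^{1+\frac\beta{2+\beta}}\,.
\end{equation}

Consider affinely independent linear forms $q_0,\ldots,q_k$ with rational coefficients. The space $H:=\bigcap_j\ker(q_j-q_0)$ has dimension $n-k$. Let $\eta>0$ be a rational number such that
\[
\max_j|(q_j-q_0)(w)|\geq8\eta|w|\qquad\forall w\in H^\perp\,.
\]
Let $S$ be the set of points of $\Omega$ from which there are $g$-geodesics $\gamma^0,\ldots,\gamma^k$ with $|p(\gamma^j)-q_j|<\eta$ for every $j$. The countably many sets obtained in this way cover $\Sigma_k$.

If $x,x'\in S$ are sufficiently close, then \eqref{eq:superdiff} applied at both points gives
\[
|\varphi(x')-\varphi(x)+q_j(w)|\leq2\eta|w|\qquad\forall j=0,\ldots,k\,.
\]
Hence $|(q_j-q_0)(w)|\leq4\eta|w|$ for every $j$, and the component of $w$ in $H^\perp$ has norm at most $|w|/2$. It follows that $U$, composed with the orthogonal projection on $H$, is bi-Lipschitz on every subset of $S$ of sufficiently small diameter.
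\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Take the charts given by Proposition \ref{pro:charts}. Let $\mathcal N$ consist of the points of $\Reg$ which they do not cover, together with the sets $\mathcal T$ of all these charts. Then $\HH^{(1+\sigma)}(\mathcal N)=0$ by Propositions \ref{pro:charts} and \ref{pro:tangent}. At a point of $\Reg\setminus\mathcal N$ distinct $g$-geodesics have distinct velocities. Thus (i) follows from \eqref{eq:angle}, and (ii) from Proposition \ref{pro:strata} with $k=1$.
\end{proof}

\subsection{Distance functions}

For a general datum, $\Sigma(g)\setminus\Reg$ may have positive $\HH^{(1)}$-measure. On the half-line $[0,\infty)$, for instance, one can choose $g$ so that two $g$-geodesics of different lengths start from the origin. We now show that this cannot happen for distance functions. The equality of the lengths enters through the identity \eqref{eq:eikonal} below.

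\begin{Proposition}[Bisectors]\label{pro:bisector}
Let $A,B\subset\X$ be non-empty, compact and disjoint, and put $Z:=\{\sfd_A=\sfd_B\}$ and $F:=\{\sfd_A<\sfd_B\}$. Then $\HH^{(1)}$ is finite on bounded subsets of $Z$, the set $F$ has locally finite perimeter, and
\[
\HH^{(1)}(Z\setminus\partial^eF)=0\,.
\]
In particular $\HH^{(1)}(Z\setminus\Reg)=0$.
\end{Proposition}

\begin{proof}
Put $u:=\sfd_A^2/2$, $v:=\sfd_B^2/2$ and $f:=u-v$. By Proposition \ref{pro:volume}, for every bounded set $D$ we have
\begin{equation}\label{eq:slab}
\mm(D\cap\{|f|<\eps\})\leq C_D\,\eps\qquad\forall\eps>0\,.
\end{equation}
As $f$ is locally Lipschitz, the first claim follows from \eqref{eq:minkowski}. The second follows by approximating the characteristic function of $F$ with $\min\{1,f^-/\eps\}$. The last one will be a consequence of \eqref{eq:perreg}.

\noindent{\bf Reduction}. At each point of $Z\setminus\partial^eF$ one of the sets $\{f<0\}$, $\{f>0\}$ has density zero. By symmetry it suffices to show that
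\[
Z^-:=\{x\in Z\ :\ \{f<0\}\text{ has density zero at }x\}
\]
is $\HH^{(1)}$-negligible. If $x\in Z^-$, then $\sup_{B_r(x)}f^-=o(r)$. Otherwise, along a sequence of radii $r$, the set $\{f<0\}\cap B_{2r}(x)$ would contain a ball of radius comparable to $r$, and by doubling its upper density would be positive. By Egorov's theorem and inner regularity, it is thus enough to prove that $\HH^{(1)}(S)=0$ for every compact $S\subset Z$ such that
\begin{equation}\label{eq:onesided}
\lim_{r\downarrow0}\frac1r\sup_{B_r(S)}f^-=0\,.
\end{equation}
Fix such an $S$. By Lemma \ref{le:laplacian} there is $L\geq1$ such that on $B_1(S)$ the functions $u,f$ are $L$-Lipschitz and $\Delta u\leq L$.

\noindent{\bf The gradient of $f$ is small near $S$}. We claim that
\begin{equation}\label{eq:smallenergy}
\lim_{r\downarrow0}\frac1r\int_{B_{4r}(S)}|\nabla f|^2\,\d\mm=0\,.
\end{equation}
Since $|\nabla u|^2=2u$ and $|\nabla v|^2=2v$, we have
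\begin{equation}\label{eq:eikonal}
\langle\nabla u,\nabla f\rangle=\tfrac12|\nabla f|^2+f\qquad\mm\text{-a.e.}
\end{equation}
Fix $M\geq8$. By \eqref{eq:onesided}, for small $r$ we have $f\geq-r$ on $B_{Mr}(S)$. Put
\[
\eps:=4Lr\,,\qquad\eta:=\Big(1-\frac{\sfd_S}{Mr}\Big)^+\,,\qquad W:=B_{Mr}(S)\cap\{f<\eps\}\,.
\]
Then $|f|<\eps$ on $W$, so $\mm(W)\leq Cr$ by \eqref{eq:slab}, with $C$ independent of $M$. Moreover $B_{4r}(S)\subset W$, and $\eta\geq\frac12$ on $B_{4r}(S)$. Testing $\Delta u\leq L$ with $\eta(\eps-f)^+$ gives
\[
\int_W\eta\langle\nabla u,\nabla f\rangle\,\d\mm\leq\int_W(\eps-f)\,L\,(\eta+|\nabla\eta|)\,\d\mm\leq2\eps L\Big(1+\frac1{Mr}\Big)\mm(W)\,.
\]
Taking \eqref{eq:eikonal} into account we deduce
\[
\frac14\int_{B_{4r}(S)}|\nabla f|^2\,\d\mm\leq\Big(\eps+2\eps L+\frac{8L^2}{M}\Big)Cr\,.
\]
We divide by $r$, let $r\downarrow0$ and then $M\to\infty$. This proves \eqref{eq:smallenergy}.

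\noindent{\bf Conclusion}. Fix $\kappa\in(0,1)$ and let $(x_i)$ be a maximal $r$-separated subset of $S$. The balls $B_r(x_i)$ cover $S$, and the balls $B_{4r}(x_i)$ have bounded overlap. Let $J$ be the set of indices for which $|f|<\kappa r$ on $B_r(x_i)$. By \eqref{eq:slab}
\[
\sum_{i\in J}h_1(B_r(x_i))\leq C\kappa\,,
\]
with $C$ independent of $\kappa$ and $r$. If $i\notin J$, there is $y\in B_r(x_i)$ with $|f(y)|\geq\kappa r$, while $f(x_i)=0$. On the balls of radius $\kappa r/4L$ centered at $x_i$ and at $y$ we then have $|f|\leq\kappa r/4$ and $|f|\geq3\kappa r/4$ respectively. Doubling, \eqref{eq:poincare} on $B_{2r}(x_i)$ and H\"older's inequality give
\[
\mm(B_r(x_i))\leq C_\kappa\int_{B_{4r}(x_i)}|\nabla f|^2\,\d\mm\,.
\]
By \eqref{eq:smallenergy}, $\sum_{i\notin J}h_1(B_r(x_i))\to0$ as $r\downarrow0$. Hence $\HH^{(1)}(S)\leq C\kappa$, and $\kappa$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
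(i) Let $x\in\Sigma(E)$. There is a rational $s\in(0,\sfd_E(x))$ such that two shortest geodesics from $x$ enter the set $E_s:=\{\sfd_E\leq s\}$ at different points. Both are nearest points to $x$ in $E_s$. Thus $\sfd_A(x)=\sfd_B(x)$, where $A,B$ are the intersections of $E_s$ with two disjoint closed balls taken from a fixed countable family. So $\Sigma(E)$ is covered by countably many bisectors. By Proposition \ref{pro:bisector} it is $\sigma$-finite for $\HH^{(1)}$ and contained in $\Reg$ up to an $\HH^{(1)}$-negligible set. We now apply Theorem \ref{thm:2} with $g=0$ on $E$ and $g=+\infty$ elsewhere.

(ii) The claim about the limit follows from Theorem \ref{thm:2}(i). Let $x\in\Reg\setminus\mathcal N$ admit three distinct shortest geodesics to $E$. In a flat chart their velocities are distinct and lie on a sphere of the norm $|\cdot|_x$, so they are affinely independent. This is impossible if $n=1$. If $n\geq2$, Proposition \ref{pro:strata} shows that such points are covered by countably many $(n-2)$-pieces.

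It remains to see that an $(n-2)$-piece $S\subset\Reg$ is negligible. Let $x\in S$ and $M\geq2$. The set $S\cap B_r(x)$ is covered by at most $C_SM^{n-2}$ balls $B_i$ of radius $r/M$ centered in $B_r(x)$. Since the measured tangent at $x$ is $\R^n$, for small $r$ each of them has measure at most $2M^{-n}\mm(B_r(x))$. Therefore
\[
\sum_ih_1(B_i)\leq2C_SM^{-1}h_1(B_r(x))\,.
\]
Choosing $M$ large, Lemma \ref{le:density} gives $\HH^{(1)}(S)=0$.
\end{proof}

\section{On optimal maps from purely unrectifiable measures}\label{sec:ot}

An optimal geodesic plan from $\mu$ to $\nu$ is a probability measure $\ppi$ on geodesics such that $(\e_0,\e_1)_*\ppi$ is an optimal coupling of $\mu$ and $\nu$ for the cost $\sfd^2$. It is induced by a map if $\ppi=T_*\mu$, where $T(x)$ is a geodesic starting from $x$.

We recall two facts about non-collapsed spaces. The set of points of $\X\setminus\Reg$ at which no tangent cone is a half-space has Hausdorff dimension at most $N-2$ \cite{DePhilippisGigli}. The set of points at which some tangent cone is a half-space is $\HH^{N-1}$-rectifiable \cite{BNS}. If the latter set is empty, $\X$ is said to have no boundary. Theorem \ref{thm:3} is case (a) of the following statement.

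\begin{Theorem}\label{thm:ot}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,N)$ space with $N\in(1,\infty)$ and $\mu,\nu\in\mathscr P_2(\X)$. Assume one of the following:
\begin{itemize}
\item[(a)] $\X$ is non-collapsed and $\mu$ vanishes on $\HH^{N-1}$-rectifiable Borel sets;
\item[(b)] $\X$ is non-collapsed and has no boundary, and $\mu$ vanishes on closed $(N-1)$-pieces and on $\HH^{N-1-\sigma}$-negligible Borel sets;
\item[(c)] $\mu$ is concentrated on $\Reg$ and vanishes on closed $(n-1)$-pieces and on $\HH^{(1+\sigma)}$-negligible Borel sets.
\end{itemize}
Then there is a unique optimal geodesic plan from $\mu$ to $\nu$, and it is induced by a map.
\end{Theorem}

\begin{proof}
Optimal geodesic plans exist, and each of them is concentrated on geodesics $\gamma$ with $(\gamma_0,\gamma_1)$ in the $c$-superdifferential of a $c$-concave function $\varphi$, where $c=\sfd^2/2$ (see e.g.\ \cite[Section 2]{GRS}). These are $g$-geodesics for $g:=-\varphi^c$.

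The closure of a piece is a piece, and a negligible set is contained in a negligible Borel set. Hence in each of the three cases Theorem \ref{thm:2}, together with the facts just recalled, shows that $\Sigma(g)$ is contained in a $\mu$-negligible Borel set. The conditional measures of the plan with respect to $\e_0$ are therefore Dirac masses, i.e.\ the plan is induced by a map. Since this applies also to the average of two optimal geodesic plans, they must coincide.
\end{proof}

Some hypothesis on rectifiable sets is needed in every space. Indeed, if $\mu$ is concentrated on the bisector of two points $y\neq z$, then all couplings of $\mu$ and $\frac12(\delta_y+\delta_z)$ have the same cost, and the product coupling is not induced by a map.

Two points remain open. In Alexandrov spaces no condition on negligible sets is required \cite{RajalaSchultz}, whereas we do not know whether the set $\mathcal N$ can be dispensed with in Theorem \ref{thm:2}(ii), and we do not expect our value of $\sigma$ to be optimal. Moreover, in collapsed spaces we control the non-regular part of $\Sigma(g)$ only for distance functions, which is why $\mu$ is assumed to be concentrated on $\Reg$ in case (c).

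\end{document}
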